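\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Birational types of uniruled threefolds with bounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth projective uniruled threefolds with bounded Betti numbers are birationally bounded, apart from an explicit class of conic bundles.
For rationally connected threefolds this leads to a necessary and sufficient condition for birational boundedness.
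We also show that the exceptions persist on a fixed manifold: there is a rational threefold which is diffeomorphic to a birationally unbounded sequence of birationally rigid Mori fibre spaces with the same Chern classes.
\end{abstract}

\maketitle

\section{Introduction}

A classical problem in the topology of algebraic varieties asks how many projective structures a given manifold can carry.
Koll\'ar \cite{Kol} showed that there are finitely many deformation types if $b_2=1$.
For simply connected Calabi--Yau threefolds, finiteness was proved by Wilson \cite{Wil} if $b_2=2$ and by Li in the recent preprints \cite{Li} if $b_2\geq 3$.
It fails for threefolds in general, as products of Dolgachev surfaces with $\PP^1$ show, cf.\ \cite{OV,Ruan}.

From the viewpoint of the minimal model program, it is natural to ask instead whether the topology bounds the \emph{birational} type.
Cascini and Tasin \cite[Corollary 4.2]{CT} gave a strong positive answer for threefolds of general type: those with bounded Betti numbers are birationally bounded.
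Their proof estimates the volume of the canonical class, and so it gives no information in negative Kodaira dimension.
There, the known results concern special birational models.
For instance, Schreieder and Tasin \cite{ST} bounded the Chern numbers of smooth three-dimensional Mori fibre spaces in terms of the underlying manifold, and Hao, Su and Yang \cite{HSY} classified the diffeomorphism types of the simply connected ones with torsion-free homology by numerical invariants.

In this paper we answer the birational question for uniruled threefolds.
A \emph{conic fibration} on a threefold $X$ is a dominant rational map $X\dashrightarrow S$ to a smooth projective surface whose generic fibre is birational to a smooth conic.
This conic is determined by its class $\alpha\in\Br(\C(S))[2]$.
The \emph{ramification curve} $D\subset S$ is the union of the curves along which $\alpha$ has a non-trivial residue.

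Our first result reads as follows.

\begin{theorem}\label{thm:uniruled}
Fix an integer $N$. Outside a birationally bounded set, every smooth projective uniruled threefold $X$ with $b_1(X)+b_2(X)+b_3(X)\leq N$ has a conic fibration $X\dashrightarrow S$, with ramification curve $D$, such that
\begin{enumerate}[(a)]
\item $S$ has Kodaira dimension zero and $D$ is empty, or
\item $S$ has an elliptic fibration and $D$ is contained in a union of fibres.
\end{enumerate}
\end{theorem}

Both cases are needed, as one sees from products of $\PP^1$ with K3 surfaces and with Dolgachev surfaces.
These examples inherit their unboundedness from the base of the maximal rationally connected fibration, and one might expect the phenomenon to disappear when $X$ is rationally connected.
It does not, but it is then measured by a single integer.

Let $X$ have a conic fibration over a Halphen surface $S$, that is, a rational surface with a relatively minimal elliptic fibration.
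If $D$ is non-empty and contained in fibres, then $D\equiv -dK_S$ for an integer $d\geq 1$ (see Lemma \ref{lem:halphen}), and we say that $X$ is of \emph{Halphen type $d$}.

\begin{theorem}\label{thm:RC}
A set of rationally connected threefolds is birationally bounded if and only if there is an integer $N$ such that each of its members
\begin{enumerate}[(i)]
\item is birational to a smooth projective threefold with $b_2+b_3\leq N$, and
\item is not of Halphen type $d$ for any $d>N$.
\end{enumerate}
\end{theorem}

To prove these results we run a minimal model program.
By theorems of Chen \cite{Chen} and Cascini--Zhang \cite{CZ}, it ends with a Mori fibre space $Y\to B$ whose Betti numbers and basket of singularities are bounded.
Such fibre spaces do not form a bounded family, so we have to work with the generic fibre.
If $B$ is a surface, we use the Euler number of $Y$ to bound the logarithmic volume of the complement of the discriminant.
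If $B$ is a curve, we use it to bound the number of singular fibres.

The Betti numbers do not see the integer $d$.
However, the first Pontryagin class of a smooth conic bundle determines the class of its discriminant \cite{ST}, so one could hope that the underlying manifold does.
Our last result shows that it does not, even if the Chern classes are fixed as well.

\begin{theorem}\label{thm:examples}
There are smooth projective rationally connected threefolds $X_m$, for $m=1,3,5,\dots$, each of which is a Mori fibre space, such that
\begin{enumerate}[(i)]
\item all $X_m$ are diffeomorphic and have the same Chern numbers;
\item $X_1$ is rational, while $X_m$ is birationally rigid for $m\geq 5$;
\item $X_m$ is of Halphen type $m$, and so no infinite set of the $X_m$ is birationally bounded.
\end{enumerate}
There is one such sequence whose members are pairwise not deformation equivalent, and another one for which the diffeomorphisms can be chosen to preserve all Chern classes.
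\end{theorem}

Irrational conic bundles with $H^3(X,\Z)=0$ go back to Sarkisov \cite{Sar}, whose rigidity theorem we use.
We obtain the $X_m$ from one rational conic bundle by logarithmic transformations, so they are rationally connected analogues of Dolgachev surfaces.
We do not know whether symplectic topology distinguishes the members of the second sequence.

\begin{question}
Are the rationally connected threefolds in a given symplectic deformation class birationally bounded?
\end{question}

\subsection{Conventions}
We work over $\C$, and $e$ denotes the topological Euler number.
Elliptic fibrations need not have a section.
A set of varieties is \emph{birationally bounded} if there is a morphism of schemes of finite type such that each member is birational to a fibre.
Mori fibre spaces are projective, $\Q$-factorial and terminal.

For a terminal threefold $Y$, let $\Xi(Y)$ be the sum of the indices of the points in its basket.
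We say that $Y$ has \emph{size at most $N$} if $\sum_i b_i(Y)\leq N$ and $\Xi(Y)\leq N$.
In this case $Y$ has at most $N$ non-Gorenstein points and $N!\,K_Y$ is Cartier.

\section{Mori fibre spaces over surfaces}

We begin with two facts about Brauer classes on surfaces.

\begin{lemma}[\cite{AM}]\label{lem:tree}
Let $D$ be the ramification curve of $\alpha\in\Br(\C(S))[2]$ on a smooth projective surface $S$.
Then each smooth rational component of $D$ meets the rest of $D$ in at least two points.
In particular, no connected component of $D$ is a tree of smooth rational curves.
\end{lemma}

\begin{proof}
The residue along a component $\Gamma$ is a non-trivial double cover of $\Gamma$.
By \cite[Theorem 1]{AM} it is \'etale away from the singular points of $D$.
A non-trivial cover of $\PP^1$ has at least two branch points.
\end{proof}

\begin{lemma}\label{lem:brauer}
Let $\pi\colon\mathcal U\to T$ be a smooth family of irreducible quasi-projective surfaces over a scheme of finite type.
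The threefolds which are birational to a conic over some $\C(\mathcal U_t)$ whose class is unramified on $\mathcal U_t$ form a birationally bounded set.
\end{lemma}

\begin{proof}
By purity and the Kummer sequence, such a class comes from $H^2(\mathcal U_t,\mu_2)$.
By Noetherian induction we may assume that $T$ is integral, and we may replace $T$ by any variety which is \'etale over it.

Let $\bar\eta$ be the geometric generic point of $T$ and let $\xi_1,\dots,\xi_n$ be the elements of the finite group $H^2(\mathcal U_{\bar\eta},\mu_2)$.
Period equals index over the function field of $\mathcal U_{\bar\eta}$ by \cite{dJ}, so each $\xi_j$ is generically a symbol $(a_j,b_j)$.
After replacing $T$, the classes $\xi_j$ are defined on $\mathcal U$, and there is a fibrewise dense open subset of $\mathcal U$ on which $a_j,b_j$ are units and $\xi_j=(a_j,b_j)$.

By \cite[Th.\ finitude, 1.9]{Del} we may also assume that $R^2\pi_*\mu_2$ is locally constant and commutes with base change.
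Then every class in $H^2(\mathcal U_t,\mu_2)$ is the restriction of some $\xi_j$.
Hence the threefolds in question occur birationally in the families $u^2=a_jv^2+b_jw^2$.
\end{proof}

The next lemma turns an estimate for an Euler number into an estimate for a volume.
We use the orbifold Bogomolov--Miyaoka--Yau inequality in the following form \cite{Meg}: if $(S,B)$ is a projective dlt surface pair with $B$ reduced and $K_S+B$ nef, then
\begin{equation}\label{eq:BMY}
(K_S+B)^2\leq 3e_{orb}(S\setminus B)\leq 3e(S\setminus B).
\end{equation}

\begin{lemma}\label{lem:volume}
Let $S_0$ be a projective surface with quotient singularities.
Let $Z\subsetneq S_0$ be a closed subset which contains the singular locus and has $p$ isolated points.
Let $\mu\colon S\to S_0$ be a resolution which is an isomorphism over $U=S_0\setminus Z$ and such that $B=\mu^{-1}(Z)$ is a reduced simple normal crossing divisor.
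If $K_S+B$ is big, then
$$
\vol(K_S+B)\leq 3\bigl(e(U)+\rho(S_0)+p\bigr).
$$
\end{lemma}

\begin{proof}
We run a $(K_S+B)$-MMP and follow the Euler number of the complement of the boundary.
Each step contracts a curve $\Gamma\simeq\PP^1$ on a dlt pair.

If $\Gamma$ is not in the boundary, then it meets the boundary in at most one point, by the Koll\'ar--Shokurov connectedness theorem.
The Euler number then drops by one, and no two connected components of the boundary are joined.
If $\Gamma$ is in the boundary, the Euler number is unchanged, unless $\Gamma$ is a whole connected component, in which case it increases by one.
Applying \eqref{eq:BMY} to the minimal model, we get
$$
\vol(K_S+B)\leq 3(e(U)+c),
$$
where $c$ is the number of connected components of $B$ which are contracted entirely.

Each of these components is negative definite and is the preimage of a connected component of $Z$.
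At most $p$ of them lie over isolated points.
For each of the others, choose a curve $\Gamma_0$ in its image.
Then $\Gamma_0^2=(\mu^*\Gamma_0)^2<0$.
The chosen curves are disjoint, hence numerically independent, and so $c\leq p+\rho(S_0)$.
\end{proof}

Let now $f\colon Y\to S_0$ be a three-dimensional Mori fibre space over a surface.
All fibres of $f$ are one-dimensional, and $S_0$ has Du Val singularities \cite[Theorem 1.2.7]{MP}.
Let $P\subset S_0$ be the image of the non-Gorenstein points of $Y$.
Then $S_0\setminus P$ is smooth, and over it $f$ is a flat family of plane conics \cite{Cut,MP}.
We denote by $\Delta_0\subset S_0$ the closure of its discriminant curve and put
$$
U=S_0\setminus(\Delta_0\cup P).
$$

\begin{lemma}\label{lem:euler}
If $Y$ has size at most $N$, then $e(U)$ is bounded from above in terms of $N$.
\end{lemma}

\begin{proof}
Only finitely many fibres over $S_0\setminus P$ are double lines.
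Indeed, along a curve $\{t=0\}$ of double lines the equation of $Y$ would take the form $u^2=t\,q(v,w)$, and $Y$ would have non-isolated singularities.
Let $\Delta^1\subset\Delta_0\setminus P$ be the locus over which the fibre is a pair of distinct lines.
Its complement is finite, so $e(\Delta^1)\leq e(\Delta_0\setminus P)$.

A pair of lines has Euler number $3$, and all other conics have Euler number $2$. Hence
$$
e(Y)=2e(S_0\setminus P)+e(\Delta^1)+\sum_{s\in P}e(Y_s),
$$
and therefore
$$
e(U)\leq 3e(S_0\setminus P)-e(Y)+\sum_{s\in P}e(Y_s).
$$
Here $e(S_0\setminus P)\leq 2+b_2(S_0)\leq 2+N$, $-e(Y)\leq N$ and $|P|\leq N$.

It remains to bound $e(Y_s)$.
Choose points $s_n\in U$ converging to $s$.
After passing to a subsequence, the fibres $Y_{s_n}$ converge in the Chow variety to an effective $1$-cycle of anticanonical degree $2$.
Since $f$ is equidimensional and $S_0$ is normal, $f$ is open, and so the support of this cycle is all of $Y_s$.
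Each component of $Y_s$ has anticanonical degree at least $1/N!$.
Thus the connected curve $Y_s$ has at most $2\cdot N!$ components, and $e(Y_s)\leq 1+2\cdot N!$.
\end{proof}

We also need the following consequence of the classification of rational surfaces over non-closed fields.

\begin{lemma}\label{lem:rational}
Let $C$ be a curve and let $F$ be a smooth projective geometrically rational surface over $\C(C)$ with $K_F^2\geq 5$. Then $F$ is rational over $\C(C)$.
\end{lemma}

\begin{proof}
A minimal model of $F$ over $\C(C)$ has $K^2\geq 5$, and it has a rational point by \cite{GHS}. Such a surface is rational by \cite[\S 4]{Isk}.
\end{proof}

\begin{proposition}\label{prop:surfaces}
Fix $N$. Outside a birationally bounded set, every three-dimensional Mori fibre space $f\colon Y\to S_0$ over a surface, with $Y$ of size at most $N$, has a conic fibration as in (a) or (b) of Theorem \ref{thm:uniruled}.
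\end{proposition}

\begin{proof}
Let $(S,B)$ be as in Lemma \ref{lem:volume} for $Z=\Delta_0\cup P$.
Let $\alpha$ be the class of the generic fibre of $f$ and let $D\subset S$ be its ramification curve.
Since $f$ is smooth over $U$, we have $D\leq B$. In particular, $D$ has simple normal crossings.
We distinguish three cases.

\smallskip
\emph{Case 1: $K_S+D$ is big.}
Then $K_S+B$ is big, and its volume is bounded by Lemmas \ref{lem:volume} and \ref{lem:euler}.
Log smooth pairs of log general type with reduced boundary and bounded volume are log birationally bounded, by \cite[Theorem 1.3]{HMX14} and \cite[Theorem 3.1]{HMX13}.
This means that there is a family of pairs $(\mathcal Z,\mathcal B)\to T$ of finite type, depending only on $N$, and a birational map $\mathcal Z_t\dashrightarrow S$ such that $\mathcal B_t$ contains the strict transform of $B$ and all contracted curves.
So $\alpha$ is unramified on the smooth locus of $\mathcal Z_t\setminus\mathcal B_t$.
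After stratifying $T$, Lemma \ref{lem:brauer} shows that $Y$ lies in a birationally bounded set.

\smallskip
\emph{Case 2: $K_S+\frac23D$ is not pseudo-effective.}
A $(K_S+\frac23D)$-MMP ends with a pair $(S',\frac23D')$ which has an extremal contraction of fibre type and whose log discrepancies are at least $\frac13$.

If $\rho(S')=1$, then $S'$ is a $\frac13$-lc del Pezzo surface, and these are bounded \cite{Ale}.
As $-K_{S'}-\frac23D'$ is ample, the degree of $D'$ is bounded as well, and Lemma \ref{lem:brauer} applies again.

Otherwise there is a ruling $S\to C$ whose general fibre $\ell$ satisfies $\frac23D\cdot\ell<2$, that is, $D\cdot\ell\leq 2$.
Over $\C(C)$, the threefold $Y$ is then birational to a relatively minimal conic bundle surface over $\PP^1$ with at most two singular geometric fibres.
This surface has $K^2\geq 6$, so $Y$ is birational to $C\times\PP^2$ by Lemma \ref{lem:rational}.
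Since $2g(C)\leq b_1(Y)\leq N$, these threefolds are bounded.

\smallskip
\emph{Case 3: $K_S+\frac23D$ is pseudo-effective and $K_S+D$ is not big.}
By abundance for surface pairs, $\kappa(K_S+D)$ is $0$ or $1$.

If it is $1$, a general fibre $\ell$ of the Iitaka fibration satisfies
$$
(K_S+D)\cdot\ell=0\leq (K_S+\tfrac23D)\cdot\ell .
$$
Hence $D\cdot\ell=K_S\cdot\ell=0$, and we are in case (b).

If it is $0$, then $\kappa(K_S+\frac56D)=0$ as well.
The minimal model $(S',\frac56D')$ of $(S,\frac56D)$ is thus klt with $K_{S'}+\frac56D'\equiv 0$.
The class $K_{S'}+\frac23D'\equiv-\frac16D'$ is pseudo-effective, which forces $D'=0$.
So $D$ is contracted to points with at worst rational singularities, and its connected components are trees of smooth rational curves.
By Lemma \ref{lem:tree}, $D$ is empty, and we are in case (a).
\end{proof}

\section{Mori fibre spaces over curves}

Let $\varphi\colon Y\to C$ be a three-dimensional Mori fibre space over a curve.
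Its general fibre $F$ is a smooth del Pezzo surface.
Since $Y$ is $\Q$-factorial and $\rho(Y/C)=1$, every fibre has irreducible support.
The main point of this section is that singular fibres are visible in the Euler number.

\begin{lemma}\label{lem:fibres}
Assume that $K_F^2\leq 4$. Then $e(Y_t)\leq e(F)$ for all $t\in C$.
If equality holds and $K_Y$ is Cartier along $Y_t$, then $\varphi$ is smooth along $Y_t$.
\end{lemma}

\begin{proof}
Let $\DD$ be a small disc around $t$ such that $Y_\DD=\varphi^{-1}(\DD)$ deformation retracts to $Y_t$ and $\varphi$ is smooth over $\DD\setminus\{t\}$.
Kawamata--Viehweg vanishing gives $H^i(Y_\DD,\OO)=0$ for $i>0$, and so
$$
H^2(Y_t,\Z)\simeq H^2(Y_\DD,\Z)\simeq\Pic(Y_\DD).
$$
Suppose that a line bundle $L$ on $Y_\DD$ is numerically trivial on a nearby fibre $F$.
Then it is trivial on all smooth fibres, so it has a non-zero section, and the divisor of this section is vertical.
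As the fibres are irreducible, this divisor is a rational combination of fibres, and $c_1(L)$ is torsion.
Hence the specialisation map
\begin{equation}\label{eq:sp}
H^2(Y_t,\Q)\longrightarrow H^2(F,\Q)
\end{equation}
is injective. It follows that
$$
e(Y_t)\leq 2+b_2(Y_t)\leq 2+b_2(F)=e(F).
$$

Assume now that equality holds and that $K_Y$ is Cartier along $Y_t$.
Write $Y_t=kY'$ with $Y'$ reduced.
At a Gorenstein terminal point, every $\Q$-Cartier Weil divisor is Cartier \cite[Lemma 5.1]{Kaw88}, so $Y'$ is Cartier.
Its normal bundle is numerically trivial, which gives $1=\chi(\OO_{Y_t})=k\chi(\OO_{Y'})$.
Thus $k=1$ and $Y_t$ is an integral Gorenstein surface.
The map \eqref{eq:sp} is then an isomorphism which respects the intersection forms.
In particular, the form on $H^2(Y_t,\Q)$ is non-degenerate of rank $10-K_F^2$.

Let $\sigma\colon G\to Y_t$ be the minimal resolution of the normalisation.
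By non-degeneracy, $\sigma^*$ is injective and
\begin{equation}\label{eq:rho}
\rho(G)\geq 10-K_F^2\geq 6,
\end{equation}
where the first inequality is strict if $\sigma$ contracts a curve.
The Cartier divisor $H=-\sigma^*K_{Y_t}$ is nef with $H^2=K_F^2$.
We have $K_G+H\sim -A$ for an effective divisor $A$ which contains the strict transform of the conductor.

Suppose that $A\neq 0$.
Then $K_G+H$ is not nef, so it is negative on a $K_G$-negative extremal ray.
A $(-1)$-curve in this ray would have $H$-degree zero and would be contracted by $\sigma$, against minimality.
So the ray is of fibre type and $\rho(G)\leq 2$, which contradicts \eqref{eq:rho}.

Hence $A=0$. Then $Y_t$ is normal, and $G$ is a weak del Pezzo surface with $\rho(G)=10-K_F^2$.
So $\sigma$ contracts no curve and $Y_t$ is smooth.
\end{proof}

The last step of the next proof is a uniform function field version of Scholl's finiteness theorem for del Pezzo surfaces \cite{Sch}, and it uses his reduction to the unit equation.

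\begin{proposition}\label{prop:curves}
For fixed $N$, the three-dimensional Mori fibre spaces $\varphi\colon Y\to C$ over a curve, with $Y$ of size at most $N$, form a birationally bounded set.
\end{proposition}

\begin{proof}
We have $2g(C)\leq N$.
If $K_F^2\geq 5$, then $Y$ is birational to $C\times\PP^2$ by Lemma \ref{lem:rational}.
So let $r=9-K_F^2\in\{5,6,7,8\}$. Since
$$
\sum_{t\in C}\bigl(e(F)-e(Y_t)\bigr)=e(C)e(F)-e(Y)\leq 22+N,
$$
Lemma \ref{lem:fibres} shows that $\varphi$ has at most $22+2N$ singular fibres.
Choose $\Sigma\subset C$ with $3\leq|\Sigma|\leq 22+2N$ such that $\varphi$ is smooth over $V=C\setminus\Sigma$.

Let $\mathcal F\to M$ be the universal family of marked del Pezzo surfaces of degree $9-r$.
Its fibres are the blow-ups of $\PP^2$ in $r$ ordered points in general position, where the first four points are the coordinate points and $(1:1:1)$, and the others are $(1:x_i:y_i)$.
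No three of the points are collinear, so the functions $x_i,y_i$ identify $M$ with an open subset of $(\PP^1\setminus\{0,1,\infty\})^{2r-8}$.
The finite Weyl group $W=W(E_r)$ acts on $\mathcal F\to M$ by changing the marking.

The markings of the fibres of $\varphi$ form a $W$-torsor $\tilde V\to V$, possibly disconnected.
It comes with an equivariant morphism $h\colon\tilde V\to M$ such that
\begin{equation}\label{eq:quotient}
\varphi^{-1}(V)\simeq(\tilde V\times_M\mathcal F)/W .
\end{equation}
The functions $h^*x_i$ and $h^*y_i$ omit the values $0,1,\infty$.
By the Riemann--Hurwitz formula, their degrees are at most
$$
-e(\tilde V)=|W|\bigl(2g(C)-2+|\Sigma|\bigr),
$$
which is bounded.

Let $\tilde C=\tilde V\cup\tilde\Sigma$ be the smooth compactification.
The divisor $3(K_{\tilde C}+\tilde\Sigma)$ embeds it equivariantly, and with bounded degree, in the projective space $\PP^n$ of a representation of $W$ of bounded dimension.
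There are finitely many such representations, so we may fix one.
The graph of $h$ is a $W$-invariant curve in $\PP^n\times M$, and its closure in $\PP^n\times(\PP^1)^{2r-8}$ is smooth of bounded degree.
Curves with these properties are parametrised by a constructible subset of a Hilbert scheme of finite type.
Forming the quotient \eqref{eq:quotient} over the strata of this subset proves the proposition.
\end{proof}

\section{Uniruled threefolds}

\subsection{Proof of Theorem \ref{thm:uniruled}}
Let $X$ be as in the theorem and run an MMP $X\dashrightarrow Y$.
Since $X$ is uniruled, it ends with a Mori fibre space $Y\to B$.
By \cite[Theorem 1.1]{Chen}, we have $b_i(Y)\leq b_i(X)$ for $i\neq 3$, and $b_3(Y)-b_3(X)$ is bounded from above in terms of $\rho(X)$.
By \cite[Proposition 3.3]{CZ}, we have $\Xi(Y)\leq 2\rho(X)$.
So the size of $Y$ is bounded in terms of $N$.

If $B$ is a point, then $Y$ is a $\Q$-factorial terminal Fano threefold of Picard number one, and these are bounded \cite{Kaw92}.
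The other two cases are Propositions \ref{prop:curves} and \ref{prop:surfaces}. \qed

\subsection{Halphen surfaces}
Let $S$ be a Halphen surface.
Recall that $S$ is the blow-up of $\PP^2$ in nine, possibly infinitely near, points.
Its elliptic fibration has at most one multiple fibre.
If $m\geq 1$ denotes its multiplicity, then a general fibre is linearly equivalent to $-mK_S$, and $-K_S$ is effective and nef.

\begin{lemma}\label{lem:halphen}
Suppose that the ramification curve $D$ of $\alpha\in\Br(\C(S))[2]$ is contained in fibres. Then $D$ has at worst nodes, and $D\sim-dK_S$ for an integer $d\geq 0$.
\end{lemma}

\begin{proof}
A fibre which is not of type ${}_kI_n$ becomes a tree of smooth rational curves on a suitable blow-up of $S$.
A proper subcurve of a fibre of type ${}_kI_n$ is a union of chains of such curves.
By Lemma \ref{lem:tree}, $D$ is therefore a sum of supports of fibres of type ${}_kI_n$.
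Each of these has at worst nodes and is equivalent to $-K_S$ or $-mK_S$.
\end{proof}

A \emph{standard conic bundle} is a Mori fibre space $Z\to S$ over a surface with $Z$ and $S$ smooth.
Its discriminant $\Delta$ is the ramification curve of the generic fibre.
We use two theorems of Sarkisov \cite{Sar}, see also \cite[\S 4]{Cor}.
Firstly, every conic over $\C(S)$ is the generic fibre of a standard conic bundle over a blow-up of $S$.
Secondly, if $4K_S+\Delta$ is linearly equivalent to an effective divisor, then $Z$ is birationally rigid.
More precisely, every birational map from $Z$ to a Mori fibre space $Z'\to S'$ then induces a birational map $S\dashrightarrow S'$ and an isomorphism of generic fibres.

\begin{lemma}\label{lem:degree}
Let $Y\to B$ be a Mori fibre space such that $Y$ is of Halphen type $d\geq 4$.
Then $B$ is a surface.
If $D_B\subset B$ is the ramification curve of the generic fibre and $H$ is a very ample divisor on $B$, then
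$$
d\leq 2+(2K_B+D_B)\cdot H .
$$
\end{lemma}

\begin{proof}
Let $S$, $\alpha$ and $D\sim-dK_S$ be as in the definition of Halphen type.
Let $p\colon\tilde S\to S$ be any birational morphism from a smooth projective surface, and let $\tilde D$ be the ramification curve of $\alpha$ on $\tilde S$.
It contains the strict transform of $D$, and $D$ has multiplicity at most two at every point. Hence
$$
kK_{\tilde S}+\tilde D\geq p^*(kK_S+D)\sim(d-k)p^*(-K_S)\qquad\text{for }k\geq 2.
$$
For $k=4$, this shows that Sarkisov's rigidity theorem applies to a standard model of $\alpha$.
So $B$ is birational to $S$, and the generic fibre of $Y\to B$ has class $\alpha$.

Now choose $\tilde S$ with a birational morphism $q\colon\tilde S\to B$ and take $k=2$. We get
$$
(2K_B+D_B)\cdot H=(2K_{\tilde S}+\tilde D)\cdot q^*H\geq(d-2)\,p^*(-K_S)\cdot q^*H\geq d-2,
$$
because $p^*(-K_S)$ is nef and non-zero, and $q^*H$ is nef and big.
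\end{proof}

\subsection{Proof of Theorem \ref{thm:RC}}
Assume that (i) and (ii) hold.
Smooth rationally connected varieties have $b_1=0$, and any surface they dominate is rational.
By Theorem \ref{thm:uniruled}, it thus suffices to treat the threefolds in case (b) with $S$ rational.
Passing to a relatively minimal model, we may assume that $S$ is a Halphen surface.
By Lemma \ref{lem:halphen} and (ii), we have $D\sim-dK_S$ with $0\leq d\leq N$.
Blow-ups of $\PP^2$ in nine points form a bounded family, and hence so do the pairs $(S,D)$.
We conclude by Lemma \ref{lem:brauer}.

Conversely, consider a birationally bounded set of rationally connected threefolds.
After resolving singularities and stratifying, its members are birational to fibres of a smooth projective family $\mathcal X\to T$ of rationally connected threefolds, with $T$ of finite type.
This gives (i).

To prove (ii), we may again assume that $T$ is integral and replace it by any variety which is \'etale over it.
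Run an MMP on the geometric generic fibre and spread out the resulting Mori fibre space to $\mathcal Y\to\mathcal B\to T$.
After shrinking $T$, each $\mathcal Y_t$ is terminal and birational to $\mathcal X_t$, and $\mathcal Y_t\to\mathcal B_t$ is a contraction with relatively ample anticanonical class.
We may assume that each $\mathcal Y_t$ is $\Q$-factorial, as this condition is open in families of terminal threefolds \cite[Theorem 12.1.10]{KM}.
The varieties $\mathcal Y_t$ and $\mathcal B_t$ are rationally connected with rational singularities, so their Picard numbers equal their second Betti numbers, which we may assume to be constant.
Hence each $\mathcal Y_t\to\mathcal B_t$ is a Mori fibre space.

If $\mathcal B_t$ is a surface, then the ramification curve lies in the locus over which $\mathcal Y\to\mathcal B$ is not smooth.
So it has bounded degree with respect to a relatively very ample divisor on $\mathcal B$.
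Lemma \ref{lem:degree} now bounds $d$. \qed

\section{Diffeomorphic conic bundles}

\subsection{Invariants}
We use the classification of Wall, Jupp and \v Zubr \cite{Wall,Jupp,Zub}, see also \cite{OV}.
It says that two simply connected closed oriented smooth $6$-manifolds with torsion-free homology and the same $b_3$ are diffeomorphic if there is an isomorphism between their groups $H^2(-,\Z)$ which preserves the cubic form, $w_2$ and the linear form $p_1$.
Moreover, such an isomorphism is induced by an orientation preserving diffeomorphism.

The invariants of a conic bundle are computed from the formula for $p_1$ in \cite{ST}.
A general classification along these lines is given in \cite{HSY}. We only need the following case.

\begin{lemma}\label{lem:diffeo}
Let $f\colon X\to S$ and $f'\colon X'\to S'$ be standard conic bundles over rational surfaces whose discriminants $\Delta$ and $\Delta'$ are smooth connected curves of genus one.
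Assume that $K_{X/S}^3=K_{X'/S'}^3$ and that there is an isometry $g\colon H^2(S,\Z)\to H^2(S',\Z)$ with $g(\Delta)=\Delta'$.
Then $X$ and $X'$ are diffeomorphic and have the same Chern numbers.
If also $g(K_S)=K_{S'}$, then there is a diffeomorphism which preserves the Chern classes.
\end{lemma}

\begin{proof}
The threefold $X$ is rationally connected, so it is simply connected and $H^2(X,\Z)=\Pic(X)$.
Put $\omega=K_{X/S}$.
The generic fibre $X_\eta$ has no rational point, and the preimage of a prime divisor on $S$ is prime. Hence
$$
H^2(X,\Z)=\Z\omega\oplus f^*H^2(S,\Z).
$$
From $e(X)=2e(S)+e(\Delta)=2e(S)$ we get $b_3(X)=0$.

Next we check that the homology is torsion-free, which amounts to $\Br(X)=0$.
As $X_\eta$ is a conic, any class in $\Br(X)$ is the pullback of some $\beta\in\Br(\C(S))$.
Let $\alpha$ be the class of $X_\eta$.
Since $f^*\beta$ is unramified, $\beta$ has trivial residue along each curve other than $\Delta$.
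Along $\Delta$, its residue is killed by the double cover given by the residue of $\alpha$.
So $\beta$ or $\beta-\alpha$ lies in $\Br(S)=0$, and $f^*\beta=0$.

We have $f_*\omega^2=-\Delta$ by \cite[\S 7.1]{IP} and $f_*p_1(X)=-3\Delta$ by \cite[Lemma 6]{ST}.
Together with $c_1c_2=24$, this gives, for $a\in\Z$ and $x\in H^2(S,\Z)$,
\begin{align}
(a\omega+f^*x)^3&=a^3\omega^3-3a^2\,\Delta\cdot x-6a\,x^2,\label{eq:cubic}\\
K_X^3&=\omega^3-3\Delta\cdot K_S-6K_S^2,\notag\\
p_1(X)\cdot(a\omega+f^*x)&=a(\omega^3+48-6K_S^2)-3\Delta\cdot x.\notag
\end{align}
Here $K_S^2=10-b_2(S)$ and $\Delta\cdot K_S=-\Delta^2$, so $X$ and $X'$ have the same Chern numbers.

Finally, $w_2(X)$ is the reduction of $\omega+f^*K_S$, and $g(K_S)\equiv K_{S'}$ modulo $2$ because both vectors are characteristic.
The map $a\omega+f^*x\mapsto a\omega'+f'^*g(x)$ therefore preserves the cubic form, $w_2$ and $p_1$, and so it comes from a diffeomorphism.
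If $g(K_S)=K_{S'}$, it also preserves $c_1$, and hence $c_2=\frac12(c_1^2-p_1)$.
\end{proof}

\subsection{A rational conic bundle}
Let $\psi\colon R_1\to\PP^1$ be the relatively minimal rational elliptic surface
$$
y^2=x^3+tx .
$$
Its singular fibres lie over $t=0$ and $t=\infty$ and are of type $III$ and $III^*$, respectively.
Let $D=\psi^{-1}(1)$ and consider the symbol
$$
\alpha=(x,t-1)\in\Br(\C(R_1))[2].
$$
On each smooth fibre the divisor of $x$ is $2Q-2O$, where $O$ is the origin and $Q=(0,0)$ has order two.
So $\alpha$ is unramified along horizontal curves, while its residue $x|_D$ along $D$ is non-trivial.
Along components of fibres with $t\neq 1,\infty$, the residue is a constant and hence trivial.
The fibre at infinity is a tree, so Lemma \ref{lem:tree} shows that the ramification curve of $\alpha$ is exactly $D$.

Fix $j\in\{1,2\}$. Let $S_1$ be the blow-up of $R_1$ in a point of $D$ and, if $j=2$, also in a point of $\psi^{-1}(0)$.
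By Lemma \ref{lem:tree}, the ramification curve of $\alpha$ on $S_1$ is the strict transform $\Delta$ of $D$.

We regard $V=\psi^{-1}(\PP^1\setminus\{0,1,\infty\})$ as an open subset of $S_1$.
Adjoining $\sqrt x$ and $\sqrt{t-1}$ gives an \'etale Galois cover $\tilde V\to V$ with group $G=(\Z/2)^2$.
Let the two standard generators of $G$ act on $\PP^1$ by $w\mapsto 1/w$ and $w\mapsto-w$.
Then
$$
X_V=(\tilde V\times\PP^1)/G\longrightarrow V
$$
is the Severi--Brauer scheme of an Azumaya algebra on $V$ with class $\alpha$.

Extend this algebra to a maximal order on $S_1$.
Since $\Delta$ is smooth, \cite[\S 4, Theorem 2]{AM} associates with this order a standard conic bundle
$$
f_1\colon X_1\longrightarrow S_1
$$
with discriminant $\Delta$ which restricts to $X_V$ over $V$.

\begin{lemma}\label{lem:X1}
The threefold $X_1$ is rational.
\end{lemma}

\begin{proof}
We have $\C(S_1)=\C(x,y)$ and $t-1=(y^2-x^3-x)/x$.
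As $(x,x)=(x,-1)=0$, we get $\alpha=(x,y^2-x^3-x)$.
So $X_1$ is birational to
$$
u^2-xv^2=y^2-x^3-x .
$$
This is a smooth quadric surface over $\C(x)$, which has a rational point by Tsen's theorem.
\end{proof}

\subsection{Logarithmic transformations}
Let $\DD$ be a small disc around $t=2$, with a coordinate which identifies it with the unit disc.
Then $\psi^{-1}(\DD)\simeq E\times\DD$ for an elliptic curve $E=\C/\Lambda$.
The restriction of $\tilde V$ to this set is given by a homomorphism $\tau\colon\Lambda\to G$.
The part of $X_1$ over $\DD$ is therefore $A\times\DD$, where
$$
A=(\C\times\PP^1)/\Lambda,\qquad \lambda\cdot(z,w)=(z+\lambda,\tau(\lambda)w).
$$
Translations in $z$ act on $A$, and those by elements of $2\Lambda$ act trivially.

Let $m$ be odd and let $\lambda$ be twice a primitive vector of $\Lambda$.
Then $\lambda/m$ has order $m$ in $E$.
Hence $\Z/m$ acts freely on $A\times\DD$, and on $E\times\DD$, by
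$$
(z,w,s)\longmapsto(z+\lambda/m,\,w,\,e^{2\pi i/m}s).
$$
Away from $s=0$, the quotient of $A\times\DD$ is identified with $A\times(\DD\setminus\{0\})$ by
$$
(z,w,s)\longmapsto\Bigl(z-\frac{\lambda}{2\pi i}\log s,\,w,\,s^m\Bigr),
$$
which is well defined because $\lambda\in2\Lambda$.
We use this map to replace $A\times\DD\subset X_1$ and $E\times\DD\subset S_1$ by their quotients.
The result is a holomorphic conic bundle
$$
f_m\colon X_m\longrightarrow S_m
$$
which agrees with $f_1$ outside $\DD$.

\begin{lemma}\label{lem:Xm}
The surface $S_m$ is the blow-up in $j$ points of a Halphen surface $R_m$ on which $D\sim-mK_{R_m}$.
The map $f_m$ is a standard conic bundle with discriminant $\Delta$, and $K_{X_m/S_m}^3$ does not depend on $m$.
\end{lemma}

\begin{proof}
By construction, $S_m$ is the blow-up in $j$ points of a logarithmic transform $R_m$ of $R_1$ of multiplicity $m$.
We have $e(R_m)=12$ and so $\chi(\OO_{R_m})=1$.
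By the canonical bundle formula \cite[V.12]{BHPV}, $-K_{R_m}$ is the class of the reduced fibre over the centre of $\DD$.
Hence all plurigenera vanish and $q(R_m)=0$.
So $b_1(R_m)=0$ and $R_m$ is projective, and it is rational by Castelnuovo's criterion.

Since $-K_{X_m}$ is relatively ample, $X_m$ is projective.
The conic bundle has not been changed near $\Delta$, so the preimage of every irreducible curve is still irreducible, and $f_m$ is standard.

The group $G$ preserves the Fubini--Study metric on $\PP^1$.
Choose a hermitian metric on $K_{X_1/S_1}$ which is induced by it over a neighbourhood of the closure of $\DD$.
The action of $\Z/m$ and the gluing map fix the coordinate $w$, so this metric induces one on $K_{X_m/S_m}$.
Let $\theta_m$ be its Chern form.
Over $\DD$, it is locally the pullback of a $2$-form on $\PP^1$, and so $\theta_m^3=0$ there.
Outside $\DD$, it agrees with $\theta_1$.
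Hence $\int_{X_m}\theta_m^3=\int_{X_1}\theta_1^3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:examples}}
By Lemma \ref{lem:Xm}, the threefold $X_m$ is of Halphen type $m$, so (iii) follows from Theorem \ref{thm:RC}.

Let $\Phi\in H^2(S_m,\Z)$ be the pullback of $-K_{R_m}$.
It satisfies $\Phi^2=0$, and it is primitive because $R_m$ contains a $(-1)$-curve.
Let $E_1$ be the exceptional curve over the point of $D$.
Let $E_2$ be the second exceptional curve if $j=2$, and put $E_2=0$ if $j=1$. Then
$$
\Delta=m\Phi-E_1,\qquad K_{S_m}=-\Phi+E_1+E_2 .
$$
For $m\geq5$ the class $4K_{S_m}+\Delta=(m-4)\Phi+3E_1+4E_2$ is effective.
So (ii) follows from Sarkisov's theorem and Lemma \ref{lem:X1}.
It remains to prove (i) and the last assertion.

\smallskip
Let $j=1$. The unimodular lattice $H^2(S_m,\Z)$ has signature $(1,10)$, and $\Delta^2=-1$.
Since $m$ is odd, $\Delta\equiv K_{S_m}$ modulo $2$, so $\Delta$ is characteristic. Hence
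$$
H^2(S_m,\Z)=\Z\Delta\oplus\Delta^\perp,
$$
where $\Delta^\perp$ is even and unimodular of signature $(1,9)$.
Such a lattice is unique up to isometry.
By Lemmas \ref{lem:diffeo} and \ref{lem:Xm}, this proves (i).

We claim that these $X_m$ are pairwise not deformation equivalent.
The cubic form \eqref{eq:cubic} is the product of $a$ with a quadratic form of rank at least $11$.
So $f_m^*H^2(S_m,\Z)$ is intrinsic: it is the lattice of the only hyperplane on which the cubic form vanishes.
On this lattice, $c_1^2+p_1$ is the linear form given by
$$
(f_m)_*(c_1^2+p_1)=(-4K_{S_m}-\Delta)-3\Delta=-4(m-1)\Phi .
$$
Its image is $4(m-1)\Z$. So $m$ is a deformation invariant, as claimed.

\smallskip
Let $j=2$. The classes $\Delta$ and $L=K_{S_m}+\Delta=(m-1)\Phi+E_2$ satisfy
$$
\Delta^2=L^2=-1,\qquad\Delta\cdot L=0 .
$$
They span an orthogonal direct summand of $H^2(S_m,\Z)$ which contains the characteristic vector $K_{S_m}=L-\Delta$.
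Its complement is thus again the even unimodular lattice of signature $(1,9)$.
So there is an isometry $H^2(S_m,\Z)\simeq H^2(S_1,\Z)$ which preserves both $\Delta$ and the canonical class.
By Lemmas \ref{lem:diffeo} and \ref{lem:Xm}, there is a diffeomorphism $X_m\simeq X_1$ which preserves the Chern classes. \qed

\end{document}
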